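\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newcommand{\ic}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\step}[1]{\medskip\noindent\underline{\emph{#1}}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{statement}[theorem]{Statement}

\begin{document}

\title[Almost global existence versus stability]{Almost global existence versus stability for Hamiltonian PDEs on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study semilinear Hamiltonian PDEs whose small divisors are bounded below by a negative power of the largest frequency. Bambusi, Bernier, Gr\'ebert and Imekraz proved that small solutions exist almost globally, with a loss of derivatives, and left open whether the highest Sobolev norm stays bounded. We first remove the Weyl law, the asymptotics of the clusters and the multilinear estimates from their theorem. We then show that the answer to their question depends on the geometry. For the Klein--Gordon equation on any flat torus and almost every mass, data of size $\eps$ in $H^{s+1}\times H^s$ stay of size $\eps$ in the same space for $|t|\le\eps^{-r}$, with $r$ arbitrary and $s$ large. In contrast, for every $\delta>0$ there is a compact manifold on which this fails before time $\eps^{-1-\delta}$, for almost every mass and every large $s$.
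\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In a basis of eigenfunctions of their linear part, many dispersive equations on a confined domain take the form
\begin{equation}\label{eq:pde}
\ic\partial_t u=\Omega u+g(u),\qquad \Omega u=(\omega_ju_j)_{j\in\mathcal J}.
\end{equation}
Here $\mathcal J$ is countable, $\omega_j>0$, and $g=\nabla G$ is at least quadratic. We measure regularity in the spaces
$$
X^s:=\Big\{u\in\mathbb C^{\mathcal J}\ \Big|\ \|u\|_s^2:=\sum_j\langle\omega_j\rangle^{2s}|u_j|^2<\infty\Big\}.
$$
The local theory controls a solution of size $\eps$ for times of order $\eps^{-1}$. Birkhoff normal forms give longer times if one has lower bounds for the small divisors $|\pm\omega_{j_1}\pm\dots\pm\omega_{j_q}|$. We speak of \emph{strong} non resonance when the bound is a power of the third largest frequency involved, and of \emph{weak} non resonance when it is a power of the largest one. There are two conclusions that one may hope for.

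\begin{statement}[Almost global existence]\label{st:E}
Given $r\ge1$ and $s$ large enough, solutions of small initial size $\eps$ in $X^s$ exist for $|t|\le\eps^{-r}$.
\end{statement}

\begin{statement}[Almost global stability]\label{st:S}
These solutions also satisfy $\|u(t)\|_s\lesssim\eps$ for $|t|\le\eps^{-r}$, with the same $s$.
\end{statement}

Under strong non resonance, Statement \ref{st:S} goes back to Bambusi \cite{Bam03} and Bambusi--Gr\'ebert \cite{BG06}. It holds for the Klein--Gordon equation on Zoll manifolds \cite{BDGS07}. It is also known for equations with superlinear frequencies on flat tori \cite{BFM24}, a class that excludes Klein--Gordon. For that equation on a general compact manifold, and already on $\mathbb T^2$, only weak non resonance is available. Stability without loss was proved up to a time $\eps^{-A}$, with a fixed $A$, by Delort \cite{Del09} on tori and by Delort--Imekraz \cite{DI17} in general.

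\medskip

Bernier--Faou--Gr\'ebert \cite{BFG20} reached all polynomial times on $\mathbb T^d$ by controlling a norm much weaker than that of the data. Bambusi--Bernier--Gr\'ebert--Imekraz \cite{BBGI} made this an abstract theorem, which gives Statement \ref{st:E} on every compact boundaryless manifold. They assume a Weyl law, clusters with prescribed asymptotics, and multilinear estimates. Their bound on the $X^s$ norm is exponential in time, and they leave open whether this norm stays bounded. Recently Sun--Li--Dong \cite{SLD} treated manifolds with boundary, by an abstract theorem that needs no multilinear estimates but is restricted to cubic nonlinearities and to clusters of bounded width. Feola--Massetti \cite{FM26} obtained bounds, polynomial in time, for high norms on $\mathbb T^d$.

\medskip

We prove three results.
\begin{itemize}
\item For tame nonlinearities, weak non resonance alone implies Statement \ref{st:E} (Theorem \ref{thm:main}).
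\item Statement \ref{st:S} holds for Klein--Gordon on every flat torus, for almost every mass (Theorem \ref{thm:tori}).
\item Statement \ref{st:S} fails for Klein--Gordon on certain compact manifolds, for almost every mass (Theorem \ref{thm:inst}). So the loss of derivatives cannot be removed from the theorem of \cite{BBGI}.
\end{itemize}
The last two are the main novelties, and they come from one picture. After a normal form, a high frequency wave moves in the spectrum only by resonant exchanges with the low modes. On a torus we show that a chain of such exchanges cannot go far. We then build a manifold whose spectrum contains long, almost arithmetic progressions, whose step can be tuned to the frequency of a low mode.

\subsection*{Basic notations}
We write $\langle a\rangle=\sqrt{1+a^2}$, and $A\lesssim_\alpha B$ when $A\le CB$ with $C$ depending on $\alpha$ and on the equation. In the proofs, constants may depend on all fixed parameters, but never on $\eps$ or on quantities chosen as functions of $\eps$. Gradients refer to the scalar product $\Re\sum u_j\overline{v_j}$. We set $u_j^{1}=u_j$ and $u_j^{-1}=\overline{u_j}$.

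\section{Abstract theorem}

Let $s_0\ge0$ and let $\mathcal U$ be an open ball of $X^{s_0}$ centered at $0$. Let $G\in C^\infty(\mathcal U;\mathbb R)$ vanish to order three at $0$, and set $g=\nabla G$. We make two assumptions.
\begin{itemize}
\item[(H)] \emph{Tame nonlinearity.} For every $s\ge s_0$, the map $g:\mathcal U\cap X^s\to X^s$ is smooth, $\dd g$ is bounded on bounded sets, and $\|g(u)\|_s\lesssim_s\|u\|_s$.
\item[(NR)] \emph{Weak non resonance.} There are $\Upsilon\ge1$ and a partition of $\mathcal J$ into \emph{clusters}, with $\omega_j\le\Upsilon\omega_{j'}$ whenever $j,j'$ lie in the same cluster, such that the following holds. Call a monomial $u_{j_1}^{\sigma_1}\cdots u_{j_q}^{\sigma_q}$ \emph{balanced} if $\sum_{i:\,j_i\in\mathcal C}\sigma_i=0$ for each cluster $\mathcal C$. Then every unbalanced monomial satisfies
$$
|\sigma_1\omega_{j_1}+\dots+\sigma_q\omega_{j_q}|\gtrsim_q\big(\max_i\langle\omega_{j_i}\rangle\big)^{-a_q},
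$$
for some non-decreasing sequence $a_q\ge1$.
\end{itemize}
For the bound on the highest norm we also use the following property, in which $T_kg$ is the Taylor polynomial of degree $k$ at $0$.
\begin{itemize}
\item[(T)] \emph{Tame Taylor expansion.} For all $s\ge s_0$, $k\ge1$ and $u\in\mathcal U\cap X^s$,
\begin{gather*}
\|\dd^kg(0)(u_1,\dots,u_k)\|_s\lesssim_{s,k}\sum_i\|u_i\|_s\prod_{l\ne i}\|u_l\|_{s_0},\\
\|g(u)-T_kg(u)\|_s\lesssim_{s,k}\|u\|_{s_0}^k\|u\|_s .
\end{gather*}
\end{itemize}

\begin{theorem}\label{thm:main}
Assume {\rm(H)} and {\rm(NR)}. Let $r\ge1$ and $s_c\ge s_0$. There are $s_*$ and $\eps_0>0$ with the following property. If $\eps\le\eps_0$, $s\ge s_*$, and $u(0)\in X^s$ satisfies $\|u(0)\|_{s_c}\le\eps$ and $\|u(0)\|_{s_*}\le1$, then \eqref{eq:pde} has a unique solution in $C^0([-\eps^{-r},\eps^{-r}];X^s)$, and
\begin{equation}\label{eq:low}
\|u(t)\|_{s_c}\lesssim_{s_c}\eps\qquad\text{for }|t|\le\eps^{-r}.
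\end{equation}
If {\rm(T)} holds too, then on the same interval
\begin{equation}\label{eq:top}
\|u(t)\|_s\lesssim_{r,s_c,s}\|u(0)\|_s+\eps|t|^s .
\end{equation}
\end{theorem}

Some comments are in order.
\begin{itemize}
\item The hypotheses of \cite[Theorem 2.1]{BBGI} imply (H) and (NR), and their space $h^{s/\beta}$ is $X^s$. So Theorem \ref{thm:main} contains their result. It also allows every $s_c\ge s_0$.
\item The proof gives $s_*=s_c+24\,b\,a_{\lceil4b\rceil}$, where $b=r(s_c+1)+1$.
\item The separate treatment of low and high modes comes from \cite{BFG20,BBGI}. We solve the homological equation by averaging along the linear flow. This device, and the observation that it can replace multilinear estimates, appear in \cite{SLD}. That paper keeps the Weyl law, but requires smoothness of $g$ on two spaces only, so neither theorem contains the other.
\end{itemize}

\section{Applications}

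Let $\M$ be a smooth compact boundaryless Riemannian manifold of dimension $d$. Consider, for real valued $\Psi$,
\begin{equation}\label{eq:KG}\tag{KG}
\partial_t^2\Psi-\Delta\Psi+V\Psi+m\Psi=f(x,\Psi),
\end{equation}
where $m>0$, $V\ge0$ and $f$ are smooth, and $f(\cdot,0)=\partial_\Psi f(\cdot,0)=0$. Set
$$
\N_s(t):=\|\Psi(t)\|_{H^{s+1}}+\|\partial_t\Psi(t)\|_{H^s}.
$$

\subsection{Existence on compact manifolds}
Theorem \ref{thm:main} gives back \cite[Theorem 3.1]{BBGI}, now for every $s_1$ above the Sobolev embedding threshold.

\begin{corollary}\label{cor:kg}
Let $s_1>\max(0,d/2-1)$. For almost every $m>0$, every $r\ge1$, $s$ large enough and $\eps$ small enough, a solution with $\N_{s_1}(0)\le\eps$ and $\N_s(0)\le1$ exists in $H^{s+1}\times H^s$ for $|t|\le\eps^{-r}$ and satisfies $\N_{s_1}(t)\lesssim\eps$ on this interval.
\end{corollary}

\subsection{Stability on flat tori}

\begin{theorem}\label{thm:tori}
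Let $\M$ be any flat torus and $V=0$. For almost every $m>0$ and every $r\ge1$ there is $s_*$ such that the following holds for all $s\ge s_*$. If $\N_s(0)\le\eps$ and $\eps$ is small enough, depending on $r,s,m,f$, then the solution of \eqref{eq:KG} exists for $|t|\le\eps^{-r}$ and satisfies, on this interval,
$$
\N_s(t)\lesssim_{s,m}\eps .
$$
\end{theorem}

To our knowledge this is new for every $d\ge2$, even on the square torus.

\subsection{Instability on some compact manifolds}

\begin{theorem}\label{thm:inst}
For every $\delta>0$ there is a smooth metric on some product $\M=\mathbb S^3\times\mathbb T^D$ such that, for almost every $m>0$, the equation
$$
\partial_t^2\Psi-\Delta\Psi+m\Psi=\Psi^2
$$
has the following property. Let $s_1\ge0$, let $s$ be large enough depending on $s_1$ and $m$, and let $K>1$. For all small enough $\eps$ and all $\eta\in[\eps,1]$, there is a smooth solution with
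$$
\N_{s_1}(0)\le\eps,\qquad \N_s(0)\le\eta,\qquad\sup_{0\le t\le\eps^{-1-\delta}}\N_s(t)>K\eta .
$$
\end{theorem}

\begin{itemize}
\item The case $\eta=\eps$ disproves Statement \ref{st:S} under the hypotheses of \cite{BBGI}. The case $\eta=1$ answers negatively the question raised there after Theorem 2.1.
\item For quadratic nonlinearities, \cite{DI17} gives stability up to a time $\eps^{-A}$ with some $A>1$. Theorem \ref{thm:inst} shows that no single $A>1$ works for all manifolds.
\item The dimension $D$ is large and increases as $\delta\to0$. We obtain an arbitrarily large amplification, but no rate in terms of $\eps$. We do not know whether instability occurs in low dimension.
\end{itemize}

\section{Proofs of the applications}

\subsection{Klein--Gordon as an abstract system}\label{sub:kg}

Let $\Omega=\sqrt{-\Delta+V+m}$, and identify functions with their coefficients in an eigenbasis, so that $X^s=H^s(\M;\mathbb C)$. The unknown $u=\Omega^{1/2}\Psi+\ic\Omega^{-1/2}\partial_t\Psi$ satisfies $\N_s\sim\|u\|_{s+1/2}$. It solves \eqref{eq:pde} with
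$$
g(u)=-\Omega^{-1/2}f(x,\Omega^{-1/2}\Re u),\qquad G(u)=-\int_\M\int_0^{\Omega^{-1/2}\Re u}f(x,y)\,\dd y\,\dd x .
$$
The Moser estimates for products and compositions give (H) and (T) for any $s_0>(d-1)/2$. We quote the non resonance property.

\begin{proposition}[\cite{DS04,DI17}; see {\cite[Section 4.1]{BBGI}}]\label{prop:nr}
The eigenvalues of $\sqrt{-\Delta+V}$ can be grouped into clusters of uniformly bounded diameter such that, for almost every $m>0$, the eigenvalues of $\Omega$ satisfy {\rm(NR)}.
\end{proposition}

Corollary \ref{cor:kg} follows by taking $s_0=s_c=s_1+1/2$ and $s>s_*$. The condition $\|u(0)\|_{s_*}\le1$ holds by interpolation.

\subsection{Resonant chains on flat tori}

Here $\mathcal J$ is a lattice $\Gamma\subset\mathbb R^d$, the eigenfunctions are $e^{\ic j\cdot x}$, and $\omega_j=\omega(j)$ with $\omega(x)=\sqrt{|x|^2+m}$. We prove the geometric part of Theorem \ref{thm:tori}, whose proof is completed in Section \ref{sec:dyn}. The induction below is in the spirit of Nekhoroshev \cite{Nek77}. Related separation lemmas, for a fixed finite set of time frequencies, are due to Bourgain \cite{Bou95}, Berti--Bolle \cite{BB12} and Berti--Maspero \cite{BM19}. Here the number of time frequencies grows as $\eps\to0$.

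Fix $R\ge3$. The letter $B$ denotes a large integer, and $C$ denotes various exponents depending only on $R$ and $d$. Let $\mathcal T_B$ be the set of sums of at most $R$ terms $\pm\omega_j$ with $|j|\le B$. Take linearly independent $k_1,\dots,k_p\in\Gamma$ of length at most $B$, and $\tau_1,\dots,\tau_p\in\mathcal T_B$. The vector $\xi\in\mathrm{Span}(k_1,\dots,k_p)$ defined by $\xi\cdot k_i=\tau_i$ is called a \emph{resonant velocity}. There are at most $B^C$ of them.

\begin{lemma}\label{lem:dioph}
There is $D_0=D_0(R,d)$ such that, for almost every $m>0$ and all large $B$, every resonant velocity satisfies $\big|1-|\xi|^2\big|\ge B^{-D_0}$.
\end{lemma}

\begin{proof}
Let $\mathsf G$ be the Gram matrix of the $k_i$. Since $\det\mathsf G\gtrsim_\Gamma1$, we have $B^{-2}\lesssim\mathsf G^{-1}\lesssim B^{2d}$. Moreover $|\xi|^2=\tau\cdot\mathsf G^{-1}\tau$.

Fix the $k_i$ and the lattice points that occur in the $\tau_i$. Let $\pi(m)$ be the product of the quantities $1-|\xi|^2$ over all choices of signs in the $\tau_i$. It is even in each $\omega_j$, hence a polynomial in $m$, of degree at most $\ell=2^{Rd}$. At $m_1=B^{2d+6}$ we have $\tau=\sqrt{m_1}\,c+O(B^2/\sqrt{m_1})$ with $c\in\mathbb Z^p$. If $c=0$ then $|\xi|^2\lesssim B^{-2}$, and otherwise $|\xi|^2\gtrsim B^{-2}m_1$. Hence $|\pi(m_1)|\ge2^{-\ell}$.

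Let $S\subset[0,m_1]$ be the set where some factor is smaller than $B^{-D_0}$ in modulus. All factors are bounded by $B^C$ on $[0,m_1]$, so $|\pi|\le B^{C-D_0}$ on $S$. The Remez inequality
$$
\sup_{[0,m_1]}|\pi|\le(4m_1/|S|)^\ell\sup_S|\pi|
$$
gives $|S|\le B^{C-D_0/\ell}$. For $D_0$ large, the sum of these measures over the $B^C$ choices and over $B$ is finite. The Borel--Cantelli lemma concludes the proof.
\end{proof}

\begin{lemma}\label{lem:chain}
There is $K_0=K_0(R,d)\ge1$ such that the following holds for $m$ as in Lemma \ref{lem:dioph} and $B$ large. Call a \emph{chain} a finite sequence in $\Gamma$ whose consecutive terms $j,j'$ satisfy
$$
|j'-j|\le B,\qquad\mathrm{dist}(\omega_{j'}-\omega_j,\mathcal T_B)\le B^{-K_0}.
$$
Then every chain that starts at a point $j_0$ with $|j_0|\ge B^{K_0}$ stays within distance $|j_0|/2$ of $j_0$.
\end{lemma}

\begin{proof}
Let $\lambda=|j_0|$, and let $\mathcal B$ be the ball of center $j_0$ and radius $3\lambda/4$. On $\mathcal B$ we have $|\nabla^2\omega|\lesssim1/\lambda$. Set $\rho_p=B^{3-K_0+(p-1)C_1}$. We choose $C_1$ larger than all the exponents $C$ below, and then $K_0$ such that $\rho_{d+1}\le B^{-C_1}$. All steps have length at most $\rho_1\lambda$. By Taylor's formula, a step $k$ from $j$ to $j+k$ inside $\mathcal B$ satisfies
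\begin{equation}\label{eq:stepres}
|\nabla\omega(j)\cdot k-\tau|\le\rho_1\quad\text{for some }\tau\in\mathcal T_B .
\end{equation}

We claim that, for $1\le p\le d+1$, the steps of a chain in $\mathcal B$ of diameter at least $\rho_p\lambda$ span a space of dimension at least $p$. The case $p=d+1$ proves the lemma, by stopping the chain when it first leaves the ball of radius $\lambda/2$.

The claim is clear for $p=1$. Assume it for some $p\le d$. Suppose that a chain of diameter at least $\rho_{p+1}\lambda$ has steps spanning a space $F$ of dimension exactly $p$. Let $\pi_F$ be the orthogonal projection on $F$.

Let $j$ be a point of the chain. Follow the chain from $j$, in a suitable direction, until the distance to $j$ first reaches $\rho_p\lambda$. This piece lies within $2\rho_p\lambda$ of $j$. By the induction hypothesis its steps contain a basis $k_1,\dots,k_p$ of $F$. By \eqref{eq:stepres}, $|\nabla\omega(j)\cdot k_i-\tau_i|\lesssim B\rho_p$ for some $\tau_i\in\mathcal T_B$. So there is a resonant velocity $\xi\in F$ with
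$$
|\pi_F\nabla\omega(j)-\xi|\le B^C\rho_p .
$$
Since $|\nabla\omega|<1$, Lemma \ref{lem:dioph} forces $|\xi|^2\le1-B^{-D_0}$, and then $|\pi_F\nabla\omega(j)|^2\le1-B^{-D_0}/2$.

The number $b=(|j-\pi_Fj|^2+m)^{1/2}\lesssim\lambda$ is constant along the chain, and
$$
\pi_Fj=b\,\Theta(\pi_F\nabla\omega(j)),\qquad\Theta(y):=y/\sqrt{1-|y|^2}.
$$
Therefore $|\pi_Fj-b\,\Theta(\xi)|\le B^C\rho_p\lambda$. As $j-\pi_Fj$ is constant, the chain is covered by $B^C$ balls of radius $B^C\rho_p\lambda$. Its steps are shorter than this radius, so its diameter is at most $B^C\rho_p\lambda<\rho_{p+1}\lambda$. This is a contradiction.
\end{proof}

\subsection{Instability: proof of Theorem \ref{thm:inst}}

Transport along an arithmetic progression of eigenvalues is a known source of growth for linear equations with resonant time dependent potentials; see Delort \cite{Del14} and Maspero \cite{Mas22}. The new difficulty is to produce the resonance for almost every mass on one fixed manifold.

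We may assume $\delta\le1$. Fix an integer $p\ge4$ with $2/p<\delta$. By Lemma \ref{lem:dense} there is a flat torus $\mathbb F$ such that every large $\Lambda$ is within $O(\Lambda^{-p})$ of the spectrum of $-\Delta_{\mathbb F}$.

\step{Step 1: A solvable family.}
Write the points of $\mathbb S^3$ as $(\cos x\,e^{\ic\phi},\sin x\,e^{\ic\psi})$ with $0\le x\le\pi/2$, and let $J=\sin x\cos x$. For $\mu\ge1$, $n\in\mathbb N$ and $0<\mu\cos x<1$, set
$$
a=(\cos^{-2}x-\mu^2)^{1/2},\qquad b=\frac{a'}{2a}-\frac{\mu n}{a},\qquad U_{\mu,n}=n^2+b^2-b',
$$
where $'=\partial_x$. Let $\lambda_k=\mu k+n$, and let $S_k$ be a primitive of $ka+b$. Since $2ab-a'=-2\mu n$,
\begin{equation}\label{eq:Lk}
\mathcal L_k:=-\partial_x^2+\frac{k^2}{\cos^2x}+U_{\mu,n}-\lambda_k^2=-\partial_x^2+(S_k')^2-S_k''.
\end{equation}
In particular $\mathcal L_ke^{-S_k}=0$. For $\mu=1$ we have $a=\tan x$ and
$$
U_{1,n}=\frac{(n-1)^2-1/4}{\sin^2x}-\frac1{4\cos^2x}.
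$$
Thus, on functions $J^{-1/2}v(x)e^{\ic k\phi+\ic(n-1)\psi}$, the operator $-\Delta_{\mathbb S^3}$ acts on $v$ as $-\partial_x^2+k^2\cos^{-2}x+U_{1,n}-1$.

\step{Step 2: The manifold.}
Write $U_{\mu,n}-U_{1,n}=\sum_{l=0}^2n^lF_l(x,\mu)$, so that $F_l(x,1)=0$. Let $\chi_1$ be smooth, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. For small $|y|$ and $x\le1$, define
$$
\widetilde F_l(x,y)=\chi_1(x/y)F_l(x,1+e^{-1/y})\ \text{ if }y>0,\qquad\widetilde F_l(x,y)=0\ \text{ if }y\le0 .
$$
For $x\ge y/2$ and $1\le\mu\le1+e^{-1/y}$ we have $a\gtrsim y$. So each derivative of $\widetilde F_l$, in smooth coordinates on $\mathbb S^3\times\mathbb R$, is $O(y^{-C}e^{-1/y})$ for some $C$. Hence $\widetilde F_l$ is smooth near $\mathcal O=\{x\le1,\ |y|\le y_0\}$, for some small $y_0>0$. We regard $\mathcal O$ as a subset of $\mathbb S^3\times\mathbb S^1$.

For $0<\theta<y_0/2$ and $n^2\ge m$, define on $\mathcal O$
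$$
\mathcal V=\sum_{l=0}^2n^l\sum_{i=0}^{2p+6}\frac{(\theta-y)^i}{i!}\partial_y^i\widetilde F_l(x,y)+n^2(y-\theta)^2-n+1-m .
$$
By Taylor's formula, if $\mu=1+e^{-1/\theta}$ and $x\ge\theta$,
\begin{equation}\label{eq:V}
\mathcal V=U_{\mu,n}-U_{1,n}+n^2(y-\theta)^2-n+1-m+O(n^2|y-\theta|^{2p+7}).
\end{equation}
On the other hand, $\mathcal V$ lies in a fixed finite dimensional space. Indeed, expand it in the monomials $n^l\theta^i$ and $m$. Extend each coefficient to a smooth function of $(x,y)$ on $\mathbb S^3\times\mathbb S^1$, and write it as a difference of two positive ones. We get
$$
\mathcal V=\sum_{i=1}^I\beta_ih_i\ \text{ on }\mathcal O,\qquad|\beta_i|\le n^2,
$$
with smooth functions $h_i(x,y)>0$ that do not depend on $\theta,n,m$.

Choose $x_0\in(0,1/2)$ with $2\sin^2(2x_0)\max\sum_ih_i<1$. Set $\kappa=2\chi_0(x)\sum_ih_i$, where $0\le\chi_0\le1$ is smooth, equals $1$ on $[0,x_0]$ and vanishes for $x\ge2x_0$. Then $\kappa\sin^2x<1$. On $\M=\mathbb S^3\times\mathbb S^1_y\times\mathbb F^I\times\mathbb S^1_\zeta$, consider
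\begin{equation}\label{eq:lap}
\Delta=\Delta_{\mathbb S^3}-\kappa\,\partial_\psi^2+\partial_y^2+\sum_{i=1}^Ih_i\Delta_{\mathbb F,i}+h_0\,\partial_\zeta^2,
\end{equation}
where $\Delta_{\mathbb F,i}$ acts on the $i$-th copy of $\mathbb F$ and $h_0=(1-\kappa\sin^2x)^{-1}\prod_{i\ge1}h_i^{-\dim\mathbb F}$. The field $\partial_\psi$ is smooth on $\mathbb S^3$ and has length $\sin x$. So the principal symbol of \eqref{eq:lap} defines a smooth metric. By the choice of $h_0$, its volume form is the product one. Since \eqref{eq:lap} is in divergence form, it is the Laplacian of this metric. Note that $-\Delta\ge-\partial_\phi^2$ and $-\Delta\gtrsim-\partial_\psi^2$.

\step{Step 3: Parameters and quasimodes.}
Fix $m$ as in Proposition \ref{prop:nr}. We may increase $s_1$, and we take it large enough for Step 5. Let $s\ge s_1+2p$ be so large that Corollary \ref{cor:kg} applies with $r=2$.

Fix $\xi_0\ge1$ with $\arctan\sqrt{2/\xi_0}<x_0/2$. Let $\xi_1>\xi_0$ be a large number, which will be chosen in terms of $\M,m,s,K$ only. Put $\Xi=[\xi_0/2,2\xi_1]$. For an integer $q$, define $\mu>1$ and $\theta$ by
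$$
q\mu=\sqrt{q(q+2)+m},\qquad\mu=1+e^{-1/\theta}.
$$
For $\xi\in\Xi$, define $x_\xi$ by $a(x_\xi)^2=\mu/\xi$. As $q\to\infty$ we have $\mu\to1$, $\theta\to0^+$ and $x_\xi\to\arctan\xi^{-1/2}$, uniformly on $\Xi$. We fix $q$ so large that $\mu\le2$, $\theta<y_0/2$ and $x_\xi\in[2\theta,x_0/2]$ on $\Xi$. From now on, implicit constants may depend on $q,\xi_1,K$.

The function $(\cos x\,e^{\ic\phi})^q$ is a spherical harmonic of degree $q$ and does not depend on the other variables. So
$$
\Psi_0=\eps'\cos^qx\,\cos\big(q(\phi-\mu t)\big)
$$
solves the linear Klein--Gordon equation on $\M$. We take for $\eps'$ a fixed multiple of $\eps$ such that $\Psi_0$ has $\N_s\le\eps/2$ at all times.

Let $n=\lceil\eps^{-1/p}\rceil$. Choose characters $Y_i$ of $\mathbb F$ with eigenvalues $\Lambda_i=\beta_i+2(n-1)^2+O(n^{-2p})$. Let $\mathcal Y$ be a multiple of $e^{\ic(n-1)\psi}\prod_iY_i$, normalized so that $J^{-1/2}v(x,y)e^{\ic k\phi}\mathcal Y$ has the $L^2$ norm of $v$. For $x\le x_0$ and $|y|\le y_0$,
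$$
\sum_i\Lambda_ih_i-\kappa(n-1)^2=\mathcal V+O(n^{-2p}).
$$
Combine this with \eqref{eq:Lk} and \eqref{eq:V}. For $v$ supported in $(\theta,x_0)\times(-y_0,y_0)$, the operator $-\Delta+m-\lambda_k^2$ acts on $v$ as
\begin{equation}\label{eq:sep}
\mathcal L_k+\big(-\partial_y^2+n^2(y-\theta)^2-n\big)+O\big(n^2|y-\theta|^{2p+7}+n^{-2p}\big),
\end{equation}
where the last term is a multiplication operator. The second term annihilates $\mathsf g(y)=(n/\pi)^{1/4}e^{-n(y-\theta)^2/2}$. The third one multiplies its $L^2$ norm by $O(n^{-p-3/2})=O(\eps n^{-3/2})$.

For $\xi=k/n\in\Xi$, let $\varphi_k$ be the positive multiple of $e^{-S_k}$ normalized in $L^2(\theta,x_0)$. We have $S_k'=n(\xi a-\mu/a)+a'/(2a)$ and $a'>0$. So $S_k''\gtrsim n$, and $\varphi_k$ is unimodal and concentrates exponentially at $x_\xi$. Let $\mathcal A$ be a primitive of $a$, and write $\mathbb E_k[F]=\int F\varphi_k^2$. Then
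$$
\varphi_{k\pm q}=\varphi_k\,e^{\mp q\mathcal A}\,\mathbb E_k[e^{\mp2q\mathcal A}]^{-1/2},
$$
so $\varphi_{k\pm q}/\varphi_k$ is uniformly bounded. For a fixed smooth $F$, Laplace's method gives $\mathbb E_k[F]=F(x_\xi)+n^{-1}F_1(\xi)+O(n^{-2})$, uniformly on $\Xi$, with $F_1$ smooth. Hence
\begin{equation}\label{eq:ck}
c_k:=\int\cos^qx\,\varphi_k\varphi_{k+q}\,\dd x=c(\xi)+n^{-1}\tilde c(\xi)+O(n^{-2}),
\end{equation}
where $c(\xi)=\cos^qx_\xi>0$ and $\tilde c$ is smooth.

We also need correctors $\rho_k^\pm$ solving
\begin{equation}\label{eq:corr}
\mathcal L_k\rho_k^+=\cos^qx\,\varphi_{k+q}-c_k\varphi_k,\qquad
\mathcal L_k\rho_k^-=\cos^qx\,\varphi_{k-q}-c_{k-q}\varphi_k .
\end{equation}
Each right-hand side equals $\varphi_kF$, with $F$ uniformly bounded and $\mathbb E_k[F]=0$. Since $\mathcal L_k(\varphi_kh)=-\varphi_k^{-1}(\varphi_k^2h')'$, we take $\rho_k^\pm=\varphi_kh$ with $h(\theta)=0$ and
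$$
h'(x)=-\varphi_k(x)^{-2}\int_\theta^x\varphi_k^2F=\varphi_k(x)^{-2}\int_x^{x_0}\varphi_k^2F .
$$
By unimodality, one of these two formulas gives $|h'|\lesssim1$ at each point. So $|h|+|h'|\lesssim1$.

\step{Step 4: A wave packet that climbs the spectrum.}
Let $\alpha(\tau,\xi)$ be a smooth real solution of
\begin{equation}\label{eq:transport}
(\mu\xi+1)\partial_\tau\alpha+q\big(c\,\partial_\xi\alpha+\tfrac12(\partial_\xi c)\,\alpha\big)=0 .
\end{equation}
The speed is positive, so the characteristic from $\xi_0$ reaches $\xi_1$ at some time $\tau_*$. Choose $\alpha(0,\cdot)$ with $L^2$ norm $1$ and with support very close to $\xi_0$. Then the support stays in the interior of $\Xi$ for $0\le\tau\le\tau_*$. It lies in $\{\xi<2\xi_0\}$ at $\tau=0$, and in $\{\xi>\xi_1/2\}$ at $\tau=\tau_*$. Since $\int(\mu\xi+1)\alpha^2$ is conserved, $\int\alpha(\tau_*)^2\ge1/(5\xi_1)$.

Set $T=\tau_*n^2/\eps'$, so that $T\le\eps^{-1-\delta}$ for small $\eps$. For $k\in q\mathbb Z$ and $0\le t\le T$, define
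$$
\alpha_k(t)=\sqrt{q/n}\;\ic^{k/q}\,\alpha(\eps't/n^2,k/n),\qquad
w_k=\alpha_k\varphi_k+\eps'(\alpha_{k+q}\rho_k^++\alpha_{k-q}\rho_k^-),
$$
$$
W=\sum_kW_k,\qquad W_k=\chi(x,y)J^{-1/2}w_k(t,x)\,\mathsf g(y)\,e^{\ic(k\phi-\lambda_kt)}\mathcal Y .
$$
Here $\chi\in C_c^\infty((\theta,x_0)\times(-y_0,y_0))$ is fixed and equals $1$ near $[2\theta,x_0/2]\times\{\theta\}$. All errors caused by $\chi$ are exponentially small in $n$. There are $O(n)$ terms, and they are orthogonal. By Riemann sums,
\begin{equation}\label{eq:normW}
\|W(t)\|_{L^2}^2=\int\alpha(\eps't/n^2,\xi)^2\,\dd\xi+o(1).
\end{equation}
We claim that
\begin{equation}\label{eq:res}
\|(\partial_t^2-\Delta+m-2\Psi_0)W\|_{L^2}\lesssim\eps n^{-3/2}.
\end{equation}
The last term of \eqref{eq:sep} contributes $O(\eps n^{-3/2})$. Because $\lambda_{k\pm q}=\lambda_k\pm q\mu$, the rest of the $k$-th component is
$$
\ddot w_k-2\ic\lambda_k\dot w_k+\mathcal L_kw_k-\eps'\cos^qx\,(w_{k+q}+w_{k-q}).
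$$
By \eqref{eq:corr}, up to $O(\eps^2n^{-1/2})$ in $L^2$, this equals
$$
-\big(2\ic\lambda_k\dot\alpha_k+\eps'c_k\alpha_{k+q}+\eps'c_{k-q}\alpha_{k-q}\big)\varphi_k .
$$
By \eqref{eq:ck}, the expression in parentheses is
$$
\sqrt{q/n}\;\ic^{1+k/q}\,\frac{\eps'}{n}\Big(2(\mu\xi+1)\partial_\tau\alpha+q\big(2c\,\partial_\xi\alpha+(\partial_\xi c)\alpha\big)+O(1/n)\Big).
$$
It is $O(\eps n^{-5/2})$ by \eqref{eq:transport}. Summing the squares over $k$ proves \eqref{eq:res}.

Let $\mathbf P$ be the spectral projector on $\{\Omega\le10\xi_0n\}$. At $t=0$ only frequencies $\lambda_k\le5\xi_0n$ occur, and $\|(\Omega^2-\lambda_k^2)W_k\|_{L^2}\lesssim\eps n^{-1/2}$ by \eqref{eq:sep} and \eqref{eq:corr}. Since $\mathbf P$ commutes with $\partial_\phi$, it follows that
\begin{equation}\label{eq:proj}
\|\Omega(1-\mathbf P)W(0)\|_{L^2}+\|(1-\mathbf P)\partial_tW(0)\|_{L^2}\lesssim\eps .
\end{equation}

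\step{Step 5: The nonlinear solution.}
Let $\beta=c_0\eta\,n^{-s-1}$. Let $\Psi$ be the solution with data
$$
(\Psi_0,\partial_t\Psi_0)(0)+2\beta\,\Re\big(\mathbf PW(0),\mathbf P\partial_tW(0)\big).
$$
For large $n$ we have $\|W(0)\|_{L^2}\le2$ and $\|\partial_tW(0)\|_{L^2}\le10\xi_0n$. So we can fix $c_0>0$, \emph{depending only on $\M,m,s$}, such that $\N_s(0)\le\eta$. The second part of the data has size $O(n^{s_1-s})=O(\eps^2)$ in $H^{s_1+1}\times H^{s_1}$. Thus $\N_{s_1}(0)\le\eps$. By Corollary \ref{cor:kg}, the solution exists on $[0,T]$ and $\N_{s_1}(t)\lesssim\eps$. It is smooth because the data are.

We first show that $\widetilde\Psi=\Psi-\Psi_0$ satisfies
\begin{equation}\label{eq:close}
\|\widetilde\Psi(t)\|_{L^\infty}\lesssim\eps^2n^2\quad\text{on }[0,T].
\end{equation}
Write the equation as $\partial_tu=-\ic\Omega u+\mathsf B(u,u)$, with $\mathsf B$ symmetric and $\mathbb R$-bilinear. For each $\varsigma>d/2$, the algebra property of $H^\varsigma$ bounds the coefficient of $u_{j'}^{\sigma'}u_{j''}^{\sigma''}$ in $\mathsf B(u,u)_j$ by $C_\varsigma(\langle\omega_{j'}\rangle\langle\omega_{j''}\rangle/\langle\omega_j\rangle)^\varsigma$. Define $\mathsf B^\sharp$ by dividing this coefficient by $\ic(\omega_j-\sigma'\omega_{j'}-\sigma''\omega_{j''})$. Cubic monomials are never balanced, so (NR) applies. Take $\varsigma$ large and then $s_1$ large. By the Weyl law, $\mathsf B^\sharp$ is then bounded from $X^{s_1}\times X^{s_1}$ to $X^d$. Now
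$$
\partial_t\big[e^{\ic t\Omega}(u-\mathsf B^\sharp(u,u))\big]=-2e^{\ic t\Omega}\mathsf B^\sharp(u,\mathsf B(u,u)).
$$
Hence $\|u(t)-e^{-\ic t\Omega}u(0)\|_d\lesssim\eps^2+\eps^3T$, which gives \eqref{eq:close}.

Suppose, for a contradiction, that $\N_s(t)\le K\eta$ on $[0,T]$. Translations in $\psi$ and in $\mathbb F^I\times\mathbb S^1_\zeta$ are isometries of $\M$. Let $\Pi$ be the orthogonal projection on the functions that transform like $\mathcal Y$ under these translations. It commutes with $\Delta$ and with multiplication by $\Psi_0$. It annihilates $\Psi_0$, $\Psi_0^2$ and $\overline W$. On its range $-\Delta\gtrsim n^2$. Therefore
$$
(\partial_t^2-\Delta+m-2\Psi_0)\Pi\Psi=\Pi(\widetilde\Psi^2),
$$
and the tame product estimate gives
$$
\|\Pi(\widetilde\Psi^2)\|_{L^2}\lesssim n^{-s-1}\|\widetilde\Psi\|_{L^\infty}\|\widetilde\Psi\|_{H^{s+1}}\lesssim\beta\eps^2n^2\lesssim\beta\eps n^{-2}.
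$$
Set $H=\beta^{-1}\Pi\Psi-W$ and
$$
\mathcal E=\|\partial_tH\|_{L^2}^2+\|\Omega H\|_{L^2}^2-2\int\Psi_0|H|^2\gtrsim\|\partial_tH\|_{L^2}^2+n^2\|H\|_{L^2}^2 .
$$
By \eqref{eq:proj}, $\mathcal E(0)\lesssim\eps^2$. By \eqref{eq:res}, $\dot{\mathcal E}\lesssim\eps n^{-2}\mathcal E+\eps n^{-3/2}\mathcal E^{1/2}$. Since $\eps n^{-2}T\lesssim1$, we get $\mathcal E(T)^{1/2}\lesssim n^{1/2}$, and so $\|H(T)\|_{L^2}\lesssim n^{-1/2}$.

The function $W(T)$ only contains angular frequencies $k\ge n\xi_1/2$. The operators $\Delta$ and $\partial_\phi$ commute, and $-\Delta\ge-\partial_\phi^2$. With \eqref{eq:normW}, we obtain for small $\eps$
$$
\N_s(T)\ge\beta\,(n\xi_1/2)^{s+1}\big((5\xi_1)^{-1/2}-o(1)\big)\ge c_0\,2^{-s-3}\,\xi_1^{s+1/2}\,\eta .
$$
Since $c_0$ does not depend on $\xi_1$, we can choose $\xi_1$ in Step 3 so that $c_02^{-s-3}\xi_1^{s+1/2}>K$. This is the desired contradiction. \qed

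\section{Functional setting}

We return to the abstract framework. Let $X^\infty=\bigcap_sX^s$ and $Z(u)=\frac12\sum_j\omega_j|u_j|^2$.

\begin{definition}
Let $\mathscr V_k$ be the space of homogeneous polynomial maps of degree $k$ over $\mathbb R$ that are continuous from $X^s$ to $X^s$ for each $s\ge s_0$. We identify $F\in\mathscr V_k$ with its symmetric multilinear form. For $s\ge\varsigma\ge s_0$, let $[F]_{s,\varsigma}\in[0,\infty]$ be the best constant $C$ in
$$
\|F(u_1,\dots,u_k)\|_\nu\le C\sum_i\|u_i\|_\nu\prod_{l\ne i}\|u_l\|_\varsigma,\qquad\nu\in\{s,\varsigma\}.
$$
Let $\mathscr H_q$ be the space of continuous real homogeneous polynomials $P$ of degree $q$ on $X^{s_0}$ such that $\nabla P\in\mathscr V_{q-1}$.
\end{definition}

The quantity $[F]_{s,s}$ is always finite. If $F'$ is substituted into one argument of $F$, the result has norm $\lesssim[F]_{s,\varsigma}[F']_{s,\varsigma}$. We set $X_P=-\ic\nabla P$ and $\{P,P'\}=\dd P(X_{P'})$. Since
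$$
X_{\{P,P'\}}=\dd X_P(X_{P'})-\dd X_{P'}(X_P),
$$
the bracket maps $\mathscr H_q\times\mathscr H_{q'}$ to $\mathscr H_{q+q'-2}$, with the same product bound.

The \emph{monomials of} $P$ are those with a non-zero coefficient in the restriction of $P$ to finitely supported sequences. By density, the coefficients determine $P$. We call $P$ \emph{$\gamma$-resonant} if all its monomials satisfy $|\sum_i\sigma_i\omega_{j_i}|\le\gamma$.

\begin{lemma}[Averaging; compare {\cite[Lemma 3.1]{SLD}}]\label{lem:av}
Let $P\in\mathscr H_q$ and $\gamma>0$. There are $P^\flat,P^\sharp\in\mathscr H_q$, whose monomials are monomials of $P$, such that $P^\flat$ is $\gamma$-resonant, $\{P^\sharp,Z\}=P-P^\flat$ on $X^\infty$, and
$$
[\nabla P^\flat]_{s,\varsigma}+\gamma[\nabla P^\sharp]_{s,\varsigma}\lesssim[\nabla P]_{s,\varsigma}\qquad\text{for all }s\ge\varsigma\ge s_0.
$$
\end{lemma}

\begin{proof}
Let $\phi$ be a real Schwartz function of integral $1$ whose Fourier transform is supported in $[-1,1]$. Let $\psi(t)=\int_{-\infty}^t\phi-\mathbf 1_{t>0}$. Then $\psi$ decays rapidly and $\psi'=\phi-\delta_0$. Set
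$$
P^\flat(u)=\int\gamma\phi(\gamma t)P(e^{-\ic t\Omega}u)\,\dd t,\qquad P^\sharp(u)=\int\psi(\gamma t)P(e^{-\ic t\Omega}u)\,\dd t .
$$
Both operations multiply each monomial by a scalar. For $P^\flat$ this scalar is $\widehat\phi(\gamma^{-1}\sum_i\sigma_i\omega_{j_i})$, so $P^\flat$ is $\gamma$-resonant. The bounds hold because $e^{-\ic t\Omega}$ is a strongly continuous group of isometries of every $X^s$. The identity follows by integrating by parts in $t$.
\end{proof}

\section{Normal form}

\subsection{A Birkhoff normal form theorem}

\begin{proposition}\label{prop:bnf}
Let $R\ge3$, $\gamma\in(0,1]$ and $P=\sum_{q=3}^RP_q$ with $P_q\in\mathscr H_q$. There are
$$
Q=\sum_{q=3}^RQ_q,\qquad\Phi=\mathrm{Id}+\sum_{k=2}^{R-1}\Phi_k,\qquad E=\sum_{k=R}^{R^2}E_k,
$$
with $Q_q\in\mathscr H_q$ $\gamma$-resonant and $\Phi_k,E_k\in\mathscr V_k$, such that on $X^{s_0+1}$
\begin{equation}\label{eq:conj}
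\dd\Phi(u)\big(X_{Z+P}(u)\big)=X_{Z+Q}(\Phi(u))+E(u).
\end{equation}
If $\max_q[\nabla P_q]_{s,\varsigma}\le C_0$, then, with constants depending only on $R$ and $C_0$,
$$
[\nabla Q_q]_{s,\varsigma}\lesssim\gamma^{3-q},\qquad[\Phi_k]_{s,\varsigma}\lesssim\gamma^{1-k},\qquad[E_k]_{s,\varsigma}\lesssim\gamma^{2-k}.
$$
\end{proposition}

\begin{proof}
We work with formal power series whose terms are continuous polynomials on $X^\infty$, where $\Omega$ is continuous. Start with $H=Z+P$, and let $p=3,\dots,R$ in turn. Suppose that $H=Z+\sum_{q\ge3}H_q$, with $H_q\in\mathscr H_q$, $[\nabla H_q]_{s,\varsigma}\lesssim\gamma^{3-q}$, and $H_q$ $\gamma$-resonant for $q<p$. Put $\chi_p=H_p^\sharp$, so that
$$
[\nabla\chi_p]_{s,\varsigma}\lesssim\gamma^{2-p},\qquad\{Z,\chi_p\}=H_p^\flat-H_p .
$$
Compose $H$ with the formal time one flow of $\chi_p$, that is, replace $H$ by $\sum_l\frac1{l!}\{\cdot,\chi_p\}^lH$. This keeps the terms of degree less than $p$ and turns $H_p$ into $H_p^\flat$. A bracket with $\chi_p$ raises the degree by $p-2$ and costs a factor $\gamma^{2-p}$. So the bounds persist.

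Let $Q$ be the sum of the terms of degrees $3$ to $R$ in the final Hamiltonian. Let $\Phi$ be the inverse of the composed formal flows, truncated at degree $R-1$. A field $X_{\chi_p}$ has degree $k=p-1$ and size $\gamma^{1-k}$. This relation between degree and size is preserved by substitution, which gives the bound on $\Phi_k$.

The formal transformation conjugates the Hamiltonian vector fields. So \eqref{eq:conj} holds on $X^\infty$ up to terms of degree at least $R$. The terms that contain $\Omega$ have degree at most $R-1$. Hence $E$ is the part of degree at least $R$ of $\dd\Phi(X_P)-X_Q\circ\Phi$. The terms of degree $k$ in $X_P$ and $X_Q$ have size at most $\gamma\cdot\gamma^{1-k}$, which gives the bound on $E_k$. The identity extends to $X^{s_0+1}$ by density.
\end{proof}

\subsection{The equations for low and high modes}

Let $\eps$ be small, and take
$$
\gamma=\eps^{1/2},\qquad1\le N\le\eps^{-1/(3a_R)},\qquad B=\lceil2R\Upsilon N\rceil .
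$$
An index is \emph{low} if its cluster contains a frequency at most $N$, and \emph{high} otherwise. Low frequencies are at most $\Upsilon N$, and high ones exceed $N$. We write $v=z+w$ for the decomposition of a sequence into its low and high parts. Choose one frequency $\omega_{\mathcal C}$ in each cluster, and set
$$
|z|_s^2=\sum_{\mathcal C}\langle\omega_{\mathcal C}\rangle^{2s}\sum_{j\in\mathcal C}|z_j|^2,\qquad\text{so that}\quad\Upsilon^{-s}\|z\|_s\le|z|_s\le\Upsilon^s\|z\|_s .
$$

\begin{lemma}\label{lem:sys}
Assume {\rm(NR)}. Let $s\ge\varsigma\ge s_0$ and let $P$ be as above, with $[\nabla P_q]_{s,\varsigma}\lesssim1$. Let $u$ be a solution of \eqref{eq:pde}, continuous in $X^s\cap X^{s_0+1}$, such that
$$
\|u\|_\varsigma\lesssim\eps,\qquad\|g(u)-\nabla P(u)\|_\nu\lesssim\eps^{R/2}\|u\|_\nu\quad\text{for }\nu\in\{s,\varsigma\}.
$$
If $\eps$ is small enough, $v=\Phi(u)=z+w$ satisfies $\|v-u\|_s\lesssim\eps^{1/2}\|u\|_s$ and
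\begin{equation}\label{eq:sys}
\partial_t|z|_s\lesssim\|\mathcal R\|_s,\qquad\ic\partial_tw=\Omega w+A(z)w+\mathcal R^{\rm high},
\end{equation}
where $\mathcal R^{\rm high}$ is the high part of a remainder $\mathcal R$ with
\begin{equation}\label{eq:rem}
\|\mathcal R\|_s\lesssim\|w\|_\varsigma\|w\|_s+\big(\gamma^{-1}\|w\|_\varsigma^2+\eps^{R/2}\big)\|v\|_s .
\end{equation}
The operator $A(z)$ is complex linear and Hermitian on the high modes. It is bounded on $X^s$, and has norm $O(\eps)$ on $X^\varsigma$. Its entry $A_{jj'}$ vanishes unless $Q$ has a monomial equal to $\overline{u_j}u_{j'}$ times low variables, and in that case $|\omega_j-\omega_{j'}|\le B$.
\end{lemma}

\begin{proof}
By (NR), an unbalanced monomial of degree at most $R$ whose frequencies are at most $B$ has a divisor $\gtrsim\eps^{1/3}$. So it is not a monomial of $Q$. This has three consequences.
\begin{itemize}
\item The monomials of $Q$ without high index are balanced. So $Q(z)$ is invariant under a phase rotation of any one cluster.
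\item No monomial of $Q$ has exactly one high index, or exactly two with the same sign. Indeed, such a monomial is unbalanced, and $\gamma$-resonance forces its frequencies to be at most $B$.
\item The part of $Q(z+w)$ that is quadratic in $w$ is therefore a Hermitian form. By $\gamma$-resonance it only couples indices with $|\omega_j-\omega_{j'}|\le B$.
\end{itemize}
Thus $\nabla Q(z)$ is supported on low modes, and $A(z)w:=\dd\nabla Q(z)(w)$ has the stated structure. Its norm on $X^\varsigma$ is $\lesssim\sum_q\gamma^{3-q}\eps^{q-2}\lesssim\eps$.

By \eqref{eq:conj}, $\ic\partial_tv=\Omega v+\nabla Q(z)+A(z)w+\mathcal R$, where
$$
\mathcal R=\big[\nabla Q(v)-\nabla Q(z)-\dd\nabla Q(z)(w)\big]+\ic E(u)+\ic\,\dd\Phi(u)\big(-\ic(g-\nabla P)(u)\big).
$$
Each term in the square bracket has at least two arguments equal to $w$. Since $\eps\le\gamma$, this gives the terms involving $w$ in \eqref{eq:rem}. Next, $\|E_k(u)\|_s\lesssim\gamma^{2-k}\eps^{k-1}\|u\|_s=\eps^{k/2}\|u\|_s$ with $k\ge R$. The last term of $\mathcal R$, and $v-u$, are estimated by the bounds on $\Phi_k$. Finally, by the invariance above, $\Omega z+\nabla Q(z)$ does not contribute to $\partial_t|z|_s^2$.
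\end{proof}

\section{Dynamical consequences: proofs of Theorems \ref{thm:main} and \ref{thm:tori}}\label{sec:dyn}

We only treat positive times. By (H) and Gr\"onwall's lemma, a solution can be continued in $X^s$ as long as its $X^{s_0}$ norm stays small. So it suffices to prove a priori estimates.

\subsection{Proof of Theorem \ref{thm:main}}

\step{Step 1: Parameters.}
Set
$$
b=r(s_c+1)+1,\quad R=\lceil4b\rceil,\quad N=\eps^{-1/(3a_R)},\quad s_*=s_c+24ba_R .
$$
Let $P$ be the Taylor polynomial of degree $R$ of $G$. For $s'=s_c+6ba_R$, interpolation gives $\|u(0)\|_{s'}\le\eps^{3/4}$. The bounds on $[\Phi_k]_{s',s'}$ then give $\|v(0)\|_{s'}\le1$. Therefore
\begin{equation}\label{eq:w0}
\|w(0)\|_{s_c}\le N^{s_c-s'}=\eps^{2b}.
\end{equation}

\step{Step 2: A slowly varying weight.}
For $l\ge1$, let $\pi_l$ be the projection on the high indices with $(l-1)B<\omega_j\le lB$. For $L\ge1$, define
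$$
|w|_{s,L}^2=\sum_{l\ge1}\big((l+L)B\big)^{2s}\|\pi_lw\|_0^2 .
$$
Since high frequencies exceed $N\sim B$,
$$
|w|_{s,L}\sim\|w\|_s+(LB)^s\|w\|_0\lesssim L^s\|w\|_s .
$$
In the setting of Lemma \ref{lem:sys}, $\pi_{l'}A\pi_l=0$ for $|l-l'|>1$. The frequencies in two adjacent blocks are comparable. So the bound for $A$ on $X^\varsigma$ gives $\|\pi_{l\pm1}A\pi_l\|_{X^0\to X^0}\lesssim\eps$. Because $A$ is Hermitian, only the differences of consecutive weights appear in $\partial_t|w|_{s,L}^2$. These differences are $O(1/L)$ times the weights. Hence
\begin{equation}\label{eq:weight}
\partial_t|w|_{s,L}\lesssim\eps L^{-1}|w|_{s,L}+|\mathcal R^{\rm high}|_{s,L}.
\end{equation}

\step{Step 3: Bootstrap.}
Consider an interval $[0,T]\subset[0,\eps^{-r}]$ on which
$$
\|u\|_{s_c}\le4\Upsilon^{2s_c}\eps\quad\text{and}\quad\|w\|_{s_c}\le\eps^b .
$$
By Taylor's formula in $X^{s_c}$, Lemma \ref{lem:sys} applies with $s=\varsigma=s_c$. It gives $\|\mathcal R\|_{s_c}\lesssim\eps^{2b}$. Take $L=\eps^{-r}$ in \eqref{eq:weight} and use \eqref{eq:w0}. We obtain
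$$
\|w(t)\|_{s_c}\lesssim L^{s_c+1}\eps^{2b}=\eps^{b+1}.
$$
By \eqref{eq:sys}, $|z(t)|_{s_c}\le|z(0)|_{s_c}+O(\eps^2)$, so $\|u(t)\|_{s_c}\le2\Upsilon^{2s_c}\eps$. Both bounds improve the assumptions. They therefore hold up to time $\eps^{-r}$, which proves \eqref{eq:low}.

\step{Step 4: The highest norm.}
Assume (T), and let $T\le\eps^{-r}$. Then $\|g(u)\|_s\lesssim\eps\|u\|_s$. By Gr\"onwall's lemma, \eqref{eq:top} holds at time $T$ if $T\le1/\eps$, and also if $\eps$ is bounded below in terms of $s$.

Otherwise take $L=\eps T\ge1$, so that $LB\le T$. Lemma \ref{lem:sys} with $\varsigma=s_c$ gives $\|\mathcal R\|_s\lesssim\eps^b\|v\|_s$, while $\|\mathcal R\|_0\lesssim\eps^{2b}$ by Step 3. By \eqref{eq:w0} and \eqref{eq:weight}, $Y=|z|_s+|w|_{s,L}$ satisfies
$$
Y(0)\lesssim\|u(0)\|_s+T^s\eps^{2b},\qquad\partial_tY\lesssim T^{-1}Y+T^s\eps^{2b}\quad\text{on }[0,T].
$$
So $\|u(T)\|_s\lesssim Y(T)\lesssim\|u(0)\|_s+\eps T^s$. \qed

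\subsection{Proof of Theorem \ref{thm:tori}}

\step{Step 1: Parameters.}
We use the formulation of Section \ref{sub:kg} with $s_0=d$, and rename $s+1/2$ as $s$. Fix $m$ such that Proposition \ref{prop:nr} holds and Lemma \ref{lem:dioph} holds for every $R$. Let $R=\lceil2r+2\rceil$, let $K_0$ be given by Lemma \ref{lem:chain}, and take
$$
N=\eps^{-1/(3K_0a_R)},\qquad s\ge s_0+3K_0a_R(r+1).
$$
For small $\eps$ we have $\gamma\le B^{-K_0}$. Moreover $\|w\|_{s_0}\le\eps^{r+1}\|w\|_s$ for every $w$ supported on high modes.

Let $\sum_{k=2}^{R-1}f_k(x)\Psi^k$ be the Taylor polynomial of $f$. Truncate the Fourier series of each $f_k$ at $|j|\le N$, and let $P$ be the corresponding Hamiltonian. Then $[\nabla P_q]_{s,s_0}\lesssim1$ uniformly in $N$. Since the $f_k$ are smooth, the truncation error is smaller than any power of $\eps$. So Lemma \ref{lem:sys} applies with $\varsigma=s_0$ as long as $\|u\|_s\lesssim\eps$, and it gives
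\begin{equation}\label{eq:remtori}
\|\mathcal R\|_s\lesssim\eps^{r+1}\|v\|_s .
\end{equation}

\step{Step 2: Invariant blocks.}
The momentum $\sum_i\sigma_ij_i$ of a monomial of $P_q$ has length at most $N\le(q-2)N$. Under Poisson brackets the momenta add, and so do the numbers $q-2$. Averaging creates no new monomial. Hence all monomials of $Q$ have momentum of length at most $RN$.

Join two high indices $j,j'$ when $Q$ has a monomial equal to $\overline{u_j}u_{j'}$ times low variables. This relation is symmetric because $Q$ is real. It implies
$$
|j-j'|\le RN+R\Upsilon N\le B,\qquad\mathrm{dist}(\omega_{j'}-\omega_j,\mathcal T_B)\le\gamma\le B^{-K_0}.
$$
So paths in this graph are chains. Let $\mathcal D$ be a connected component.

If $\mathcal D$ contains a point with $|j|\ge B^{K_0}$, then by Lemma \ref{lem:chain} its frequencies differ by a factor at most $3$. Otherwise, every monomial that defines an edge of $\mathcal D$ has frequencies $\lesssim B^{K_0}$. Such a monomial must be balanced, since otherwise (NR) would give it a divisor $\gtrsim\eps^{1/3}$. Then $\mathcal D$ lies in a single cluster. In both cases the frequencies of $\mathcal D$ are comparable, uniformly in $\eps$ and $r$.

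\step{Step 3: Conclusion.}
Choose one frequency $\omega_{\mathcal D}$ in each component, and set
$$
Y^2=|z|_s^2+\sum_{\mathcal D}\langle\omega_{\mathcal D}\rangle^{2s}\sum_{j\in\mathcal D}|w_j|^2 .
$$
Then $Y\sim_{s,m}\|v\|_s\sim\|u\|_s$. The operator $\Omega+A(z)$ is Hermitian and preserves each component, so it does not contribute to $\partial_tY^2$. By \eqref{eq:sys} and \eqref{eq:remtori}, $\partial_tY\lesssim\eps^{r+1}Y$. For small $\eps$, this gives $Y(t)\le2Y(0)$ for $t\le\eps^{-r}$, as long as $\|u\|_s\lesssim\eps$. A continuity argument ends the proof. \qed

\appendix

\section{Flat tori with dense spectrum}

\begin{lemma}\label{lem:dense}
For each integer $p\ge1$ there is a flat torus $\mathbb F$ such that every large $\Lambda$ is within $O(\Lambda^{-p})$ of the spectrum of $-\Delta_{\mathbb F}$.
\end{lemma}

\begin{proof}
Let $\vartheta=2^{1/(p+1)}$. By Lagrange's four square theorem, a product of $p+1$ rescaled copies of the standard $\mathbb T^4$ has spectrum
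$$
\Big\{\sum_{i=0}^pn_i\vartheta^i\ \Big|\ n_i\in\mathbb Z_{\ge0}\Big\}.
$$
For an element $\sum n_i\vartheta^i$ of $\mathbb Z[\vartheta]$, call $\max|n_i|$ its height. By the pigeonhole principle, for each $l\ge0$ there is a positive $x_l\in\mathbb Z[\vartheta]$ of height at most $2^l$ with $x_l\lesssim2^{-lp}$. Its norm is a non-zero integer, and its $p$ other conjugates are $O(2^l)$. So $x_l\sim2^{-lp}$.

Write $\Lambda=M\sum_i\vartheta^i+t$, with $M\in\mathbb N$, $M\sim\Lambda$ and $0\le t\lesssim1$. Divide $t$ with remainder by $x_0$, then the remainder by $x_1$, and so on up to $x_L$. The quotients are bounded. So $t$ is within $O(2^{-Lp})$ of an element of height $O(2^L)$. Choose $2^L\sim M$ so that this height is at most $M$. Adding $M\sum_i\vartheta^i$ then makes all coefficients non-negative.
\end{proof}

\end{document}
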